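\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbC}{\mathbb C}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbP}{\mathbb P}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\un}{\mathbf 1}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\ev}{\mathrm{even}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Double ramification cycles and reconstruction in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a reconstruction theorem for cohomological field theories that holds in every genus and does not require semisimplicity. If the Frobenius algebra has $b$ generators, then the genus $g$ part of the theory is determined by the lower genera and by the classes with $bg+1$ marked points, taken along the span of the generators. This bound is optimal up to one point. In Gromov--Witten theory the result extends the first reconstruction theorem of Kontsevich and Manin to all genera.
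\end{abstract}

\maketitle

\section{Introduction}

Witten's conjecture~\cite{Wit91}, proved by Kontsevich~\cite{Kon92}, describes the intersection numbers on the moduli spaces of stable curves by the KdV hierarchy. This description is strong enough to compute all of them from an initial condition. Much work has gone into finding a similar description for the Gromov--Witten invariants of any target and, more generally, for any cohomological field theory (CohFT). For homogeneous semisimple theories this has been achieved. Dubrovin and Zhang~\cite{DZ01} constructed the hierarchy, and Givental's formula~\cite{Giv01}, proved by Teleman~\cite{Tel12}, expresses the whole theory through genus~$0$. Buryak~\cite{Bur15} attached to every CohFT, semisimple or not, the double ramification (DR) hierarchy. His conjecture that it is equivalent to the Dubrovin--Zhang hierarchy is now a theorem~\cite{BLS24,BSS24}; see~\cite{BR26} for a survey.

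Without semisimplicity, however, the hierarchy does not compute the invariants. Its equations are defined through the same higher genus classes, and its tau-function recovers the potential only up to a differential polynomial. So a basic question remains: which part of the theory is forced by universal equations, and which part is initial data?

In genus $0$ the answer is the first reconstruction theorem of Kontsevich and Manin~\cite{KM94}. It says that if $H^*(X)$ is generated by $H^2(X)$, then the three-point invariants determine all the others. Versions with descendants were found in~\cite{LP04,BK05}. Getzler~\cite{Get97} proved a reconstruction theorem in genus $1$. In higher genus there are results for particular theories, such as $\mbP^2$ in genus~$2$~\cite{BP00} and Witten's class in all genera~\cite{FSZ10}. There has also been recent progress on the Virasoro constraints for non-semisimple targets~\cite{Ope26}. To our knowledge, no general reconstruction theorem was available in genus $g\ge 2$ outside the semisimple case.

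In this paper we prove such a theorem for all CohFTs and all genera. Suppose that the Frobenius algebra is generated by $x_1,\ldots,x_b$. We show that the genus $g$ classes are determined by the lower genera and by the classes with $bg+1$ marked points, shifted along the span of the~$x_j$. For correlators we obtain an explicit list of initial data, which consists of finitely many power series in $b$ variables. The number of variables cannot be lowered, and the number of points can be lowered by at most one. If $H^*(X)$ is generated by $H^2(X)$, it follows that the Gromov--Witten theory of $X$ is determined by the three-point invariants in genus $0$ and the $(b_2g+1)$-point classes in genus $g\ge1$. We also bound the data on which the DR hierarchy depends. We do not compute the initial data, and an example shows that the axioms do not determine them.

The proof uses the DR relations of Clader and Janda~\cite{CJ18}, which extend the vanishing of the $(g+1)$-st power of the theta divisor~\cite{Hain13} to the whole moduli space. Several ingredients come from earlier work. The strategy of keeping only the leading terms of a tautological relation is that of~\cite{KM94,Get97}. The DR relations were used to reduce tautological classes to the boundary in~\cite{CGJZ18}, and were extended to stable maps in~\cite{Bae20}. The ring of Section~\ref{subsection:ideal} appears in~\cite{GZ14}. Our splitting of the diagonal is the relative K\"unneth decomposition of a curve, as used in~\cite{PTY21}, and our cocycles are modelled on higher Hochschild homology~\cite{Pir00}.

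\subsection{Organization of the paper}

Section~\ref{section:algebra} fixes the algebraic notation and proves a lemma about polynomials in three variables.

Section~\ref{section:geometry} recalls CohFTs and derives the two facts about tautological classes that we need.

Section~\ref{section:main} states the main results, Theorems~\ref{theorem:classes}, \ref{theorem:correlators} and~\ref{theorem:GW}, followed by consequences and examples.

The proofs are in Section~\ref{section:proofs}. The example showing that our bound is nearly sharp is constructed in Appendix~\ref{appendix}.

\section{Algebraic preliminaries: generators and weights}\label{section:algebra}

In Section~\ref{subsection:weights} we define the weight of a correlator. In Section~\ref{subsection:ideal} we prove the lemma that is responsible for the number $bg$ in our theorems.

\subsection{Monomials and weights}\label{subsection:weights}

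All algebras are commutative, associative and unital over~$\mbC$. Let $x_1,\ldots,x_b$ be elements of an algebra $A$. A \emph{monomial} is a formal product $\mu=x_1^{k_1}\cdots x_b^{k_b}$, and its length is $|\mu|:=\sum k_j$. We use the same letter for its value in $A$. The \emph{weight} of a symbol $\tau_{d_1}(\mu_1)\cdots\tau_{d_n}(\mu_n)$ is
$$
\sum_{i=1}^n(d_i+|\mu_i|-1).
$$
In particular, the insertions $\tau_0(x_j)$ do not change the weight.

Suppose that $A$ is finite dimensional and generated by the $x_j$. We choose an integer $D$ such that the monomials of length at most $D$ span $A$, for example $D=\dim A-1$, and put
$$
B_g:=D+(b+1)g-2.
$$

\subsection{A reduction lemma}\label{subsection:ideal}

Let $\mathcal I_g\subset\mbQ[\theta,\ell,\theta']$ be the ideal generated by the coefficients of the powers of $t$ in $(\theta+2t\ell+t^2\theta')^{g+1}$.

\begin{lemma}\label{lemma:ideal}
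For any $k\ge 0$, the power $\ell^k$ is congruent modulo $\mathcal I_g$ to a linear combination of the products $(\theta\theta')^q\ell^r$ with $2q+r=k$ and $q+r\le g$.
\end{lemma}
\begin{proof}
Consider a product $(\theta\theta')^q\ell^r$ with $q+r\ge g+1$, and let $\rho:=\min(r,g+1)$. This product is divisible by $\theta^{g+1-\rho}\ell^\rho$. The coefficient of $t^\rho$ in $(\theta+2t\ell+t^2\theta')^{g+1}$ has the form
$$
\sum_{0\le i\le\rho/2}C_i\,\theta^{g+1-\rho}(\theta\theta')^i\ell^{\rho-2i},\qquad C_0\ne 0.
$$
Hence our product is congruent to a combination of the products $(\theta\theta')^{q+i}\ell^{r-2i}$ with $i\ge 1$. This step preserves $2q+r$ and decreases $q+r$. We start from $\ell^k$ and repeat it as long as possible.
\end{proof}

\section{Geometric preliminaries: cohomological field theories and the double ramification relations}\label{section:geometry}

In Section~\ref{subsection:CohFT} we list the axioms that we use. In Section~\ref{subsection:tautological} we introduce an ideal of boundary classes, and in Section~\ref{subsection:relations} we exhibit two families of elements in it.

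Cohomology has complex coefficients, and $\deg$ denotes the complex degree. Marked points may be labelled by any finite set $I$. The map that forgets a set of points $F$ is denoted by $p_F$, or simply by $p$. Push-forward along one forgetful map commutes with pull-back along a map forgetting other points.

\subsection{Cohomological field theories}\label{subsection:CohFT}

Let $V$ be a finite dimensional vector space with a non-degenerate symmetric form $\eta$ and a vector $\un$. A \emph{CohFT}~\cite{KM94} is a collection of $S_n$-equivariant linear maps $c_{g,n}\colon V^{\otimes n}\to H^{\ev}(\oM_{g,n})$ with the following properties.
\begin{itemize}
\item We have $c_{0,3}(\un,u,v)=\eta(u,v)$ and $c_{g,n+1}(v_1,\ldots,v_n,\un)=p^*c_{g,n}(v_1,\ldots,v_n)$.
\item The pull-back of $c_{g,n}$ under a gluing map is obtained from the classes on the glued moduli spaces by inserting $\eta^{-1}$ at the two branches of the node.
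\end{itemize}
The rule $\eta(uv,w)=c_{0,3}(u,v,w)$ makes $V$ into an algebra, called the Frobenius algebra of the theory. The degree $0$ part of $c_{0,n+1}(v_1,\ldots,v_n,w)$ equals $\eta(v_1\cdots v_n,w)$. The \emph{correlators} are
$$
\left<\tau_{d_1}(v_1)\cdots\tau_{d_n}(v_n)\right>_g:=\int_{\oM_{g,n}}c_{g,n}(v_1,\ldots,v_n)\prod_{i=1}^n\psi_i^{d_i}.
$$
Given $x_1,\ldots,x_b\in V$ and formal variables $s_1,\ldots,s_b$, we put $s:=\sum s_jx_j$ and define the \emph{shifted classes}
$$
c^s_{g,n}(v_1,\ldots,v_n):=\sum_{k\ge 0}\frac{1}{k!}\,p_*c_{g,n+k}(v_1,\ldots,v_n,s,\ldots,s)\in H^*(\oM_{g,n})[[s_1,\ldots,s_b]].
$$

The Gromov--Witten classes $c_{g,n,\beta}$ of a smooth projective variety $X$ are indexed by effective curve classes $\beta$. They satisfy the same axioms with $V=H^*(X)$, where $\beta$ is distributed between the two sides of a separating node and odd classes bring the usual signs. The classes $c_{0,n,0}$ are given by the cup product. In addition, we have the divisor and dimension axioms:
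\begin{gather}
p_*c_{g,n+1,\beta}(v_1,\ldots,v_n,x)=(x\cdot\beta)\,c_{g,n,\beta}(v_1,\ldots,v_n),\qquad x\in H^2(X),\label{eq:divisor}\\
\deg c_{g,n,\beta}(v_1,\ldots,v_n)=(g-1)\dim X-c_1(X)\cdot\beta+\sum\deg v_i.\label{eq:dimension}
\end{gather}
The corresponding correlators are the ancestor invariants. The descendant invariants can be expressed through them and the genus $0$ theory~\cite{KM98}.

\subsection{Tautological classes}\label{subsection:tautological}

The tautological ring $R^*(\oM_{g,I})\subset H^*(\oM_{g,I})$ is spanned by the push-forwards of monomials in $\psi$- and $\kappa$-classes from the boundary strata, including the whole space. These rings are preserved by push-forwards and pull-backs along forgetful and gluing maps~\cite[Appendix~A]{GP03}. In genus $0$ all classes are tautological~\cite{Kee92}.

A monomial in $\psi$- and $\kappa$-classes is a linear combination of push-forwards of $\psi$-monomials along forgetful maps. Therefore the correlators of genus at most $g$ determine the integrals of $c_{g,n}$ against all tautological classes.

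Fix $g\ge 1$ and a nonempty set $I$. For $S\subset I$ with $|S|\ge 2$, consider the gluing map
$$
\iota_S\colon\oM_{g,(I\setminus S)\sqcup\{\bullet\}}\times\oM_{0,S\sqcup\{\bullet\}}\to\oM_{g,I}.
$$
We call its image a \emph{tail divisor} and denote the class of the image by $\delta_S$. On any other boundary divisor, all components of the normalized curve have genus less than $g$. Let $\cB_I$ be the span of the push-forwards of tautological classes from these other divisors. It is a graded ideal of $R^*(\oM_{g,I})$. These ideals are preserved by pull-backs along forgetful maps and by attaching a rational tail.

Let $K_i$ be the pull-back of $\psi_i$ from $\oM_{g,\{i\}}$, so that $\psi_i=K_i+\sum_{S\ni i}\delta_S$. Put
$$
\Delta_{ij}:=\sum_{S\supset\{i,j\}}\delta_S\quad\text{for $i\ne j$},\qquad\Delta_{ii}:=-K_i.
$$
The class $\Delta_{ij}$ is pulled back from $\oM_{g,\{i,j\}}$.

\subsection{Double ramification relations}\label{subsection:relations}

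For vectors $a,a'\in\mbZ^I$ whose coordinates sum to zero, let
$$
Q(a,a'):=\sum_{i,j\in I}a_ia'_j\Delta_{ij}.
$$

\begin{lemma}\label{lemma:DR}
We have $Q(a,a)^{g+1}\in\cB_I$.
\end{lemma}
\begin{proof}
Pixton's class $P_g(a)$ is a sum of tautological classes indexed by stable graphs. Its part of degree $g$ equals $2^g\DR_g(a)$~\cite{JPPZ17}, and its parts of degree greater than $g$ vanish~\cite[Theorem~1.1]{CJ18}. The graphs with cycles contribute elements of $\cB_I$. The trees contribute $\exp\left(\sum a_i^2\psi_i-\sum_\delta a_\delta^2\,\delta\right)$, where $\delta$ runs over the separating boundary divisors and $a_\delta$ is the sum of the $a_i$ on one side of the node (see~\cite[Section~0.5]{JPPZ17}). Modulo $\cB_I$ the exponent equals
$$
\sum_i a_i^2\psi_i-\sum_S\Big(\sum_{i\in S}a_i\Big)^2\delta_S=\sum_i a_i^2K_i-\sum_{i\ne j}a_ia_j\Delta_{ij}=-Q(a,a).
$$
It remains to take the part of degree $g+1$.
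\end{proof}

We also use the following form of the vanishing theorems of Looijenga~\cite{Loo95} and Ionel~\cite{Ion02}. For $g\ge 1$, every monomial of degree at least $g$ in $\psi$- and $\kappa$-classes on $\oM_{g,I}$ is a sum of push-forwards of tautological classes from boundary divisors. This is~\cite[Proposition~2]{FP05}. A constructive proof by means of the DR relations is given in~\cite{CGJZ18}.

\begin{lemma}\label{lemma:vanishing}
We have $R^d(\oM_{g,I})\subset\cB_I$ for $d>g-2+|I|$.
\end{lemma}
\begin{proof}
We use induction on $|I|$. Since $d\ge g$, any class in $R^d$ is, modulo $\cB_I$, a sum of classes $\iota_{S*}(\gamma_1\otimes\gamma_0)$ with tautological $\gamma_1$ and $\gamma_0$. If $|I|=1$, there are no such terms. Otherwise $\deg\gamma_0\le|S|-2$, and hence $\deg\gamma_1>g-2+(|I|-|S|+1)$. So the induction hypothesis applies to $\gamma_1$.
\end{proof}

\section{Main results}\label{section:main}

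We first state the reconstruction theorems, then list some consequences and give examples. Theorems~\ref{theorem:classes}--\ref{theorem:GW} and Propositions~\ref{proposition:homogeneous}--\ref{proposition:hierarchy} are proved in Section~\ref{section:proofs}.

We say that some data \emph{determine} a quantity if any two theories that satisfy the relevant axioms of Section~\ref{subsection:CohFT} and share these data also share the quantity.

\subsection{Reconstruction theorems}

Consider an arbitrary CohFT and any generators $x_1,\ldots,x_b$ of its Frobenius algebra. Let $g\ge 1$.

\begin{theorem}\label{theorem:classes}
All the classes $c_{g,n}$ are determined by the classes of genus less than $g$ together with the shifted classes $c^s_{g,bg+1}$.
\end{theorem}

\begin{theorem}\label{theorem:correlators}
All the correlators of genus $g$ are determined by the correlators of genus less than $g$ together with the correlators $\left<\tau_{d_1}(\mu_1)\cdots\tau_{d_n}(\mu_n)\right>_g$ of weight at most $B_g=D+(b+1)g-2$.
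\end{theorem}

The string and dilaton equations remove the insertions $\tau_0(\un)$ and $\tau_1(\un)$ and preserve the weight, except in two correlators on $\oM_{1,1}$. All the other insertions apart from the $\tau_0(x_j)$ have positive weight. Thus the initial data in Theorem~\ref{theorem:correlators} amount to finitely many power series in $s_1,\ldots,s_b$.

Now let $X$ be any smooth projective variety. Choose $x_1,\ldots,x_b\in H^2(X)$, and let $W$ be the subalgebra that they generate under the cup product. We say that $(h,\beta')$ is of \emph{lower order} than $(g,\beta)$ if either $h<g$, or $h=g$ and $\beta-\beta'$ is a nonzero effective class.

\begin{theorem}\label{theorem:GW}
Let $g\ge 1$.
\begin{enumerate}
\item Let $m\ge 1$. The classes $c_{g,n,\beta}$ with $m$ insertions from $H^{\ev}(X)$ and any number of insertions from $W$ are determined by the classes of lower order and by $c_{g,m+bg,\beta}$. The same is true if all classes are replaced by their integrals against tautological classes.
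\item Suppose that
$$
c_1(X)\cdot\beta>(\dim X+b-2)g+1.
$$
Then the correlators of genus $g$ and degree $\beta$ with insertions from $W$ are determined by the correlators of lower order.
\end{enumerate}
\end{theorem}

\subsection{Main consequences}

\subsubsection{The first reconstruction theorem in all genera}

\begin{corollary}
Suppose that $H^*(X)$ is generated by $H^2(X)$, and let $b=\dim H^2(X)$. Then all the Gromov--Witten classes of $X$ are determined by the classes $c_{0,3,\beta}$ and $c_{g,bg+1,\beta}$, $g\ge 1$. If $X$ is Fano, then finitely many numbers determine all the correlators of genus at most $g$.
\end{corollary}
\begin{proof}
In genus $0$ this is~\cite[Theorem~3.1]{KM94}. In higher genus we apply part~(1) of Theorem~\ref{theorem:GW} with $m=1$ and use induction on the genus and the degree. If $X$ is Fano, then~\eqref{eq:dimension} shows that for fixed $h$ and $n$ only finitely many classes $c_{h,n,\beta}$ are nonzero.
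\end{proof}

The first assertion applies, for example, to all surfaces with $b_1=0$, to all threefolds with $b_1=b_3=0$, and to projective bundles over them.

\subsubsection{Homogeneous theories}

Suppose that $V$ has a basis $e_i$ and that there are numbers $q_i$ and $\hat c$ and a vector $\xi\in V$ such that
\begin{gather}\label{eq:homogeneity}
p_*c_{g,n+1}(e_{i_1},\ldots,e_{i_n},\xi)=\Big(\hat c(g-1)+\sum_l q_{i_l}-\mathrm{Deg}\Big)c_{g,n}(e_{i_1},\ldots,e_{i_n}),
\end{gather}
where $\mathrm{Deg}$ multiplies a class by its degree. Then the theory is called homogeneous, and $\xi$ is the value of its Euler field at the origin.

\begin{proposition}\label{proposition:homogeneous}
Suppose that $\xi$ generates the Frobenius algebra. Among the theories satisfying~\eqref{eq:homogeneity} with given $e_i$, $q_i$, $\hat c$ and $\xi$, the genus $g\ge 1$ part is determined by the lower genera and by $c_{g,g+1}$.
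\end{proposition}

Here multiplication by $\xi$ may have one Jordan block of any size for each eigenvalue, and the initial data in each genus are finite dimensional. If all the blocks have size one, Teleman's theorem says that no initial data are needed in positive genus.

\subsubsection{Tautological theories}

\begin{proposition}\label{proposition:tautological}
In the setting of Theorem~\ref{theorem:classes}, suppose that the classes of genus less than $g$ and the coefficients of $c^s_{g,bg+1}$ are tautological. Then all the classes $c_{g,n}$ are tautological.
\end{proposition}

The cohomology of $\oM_{g,g+1}$ is tautological for $1\le g\le 4$ (see~\cite{CL22}). Hence a CohFT whose Frobenius algebra has one generator is tautological in genus at most $4$, for any number of marked points.

\subsubsection{The DR hierarchy}

In the Hamiltonians of the DR hierarchy~\cite{Bur15}, the coefficient of $\hbar^g$ is built from the integrals of $\lambda_g\psi_1^d\,c_{g,n+1}$ over the cycles $\DR_g(0,a_1,\ldots,a_n)$.

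\begin{proposition}\label{proposition:hierarchy}
The DR hierarchy modulo $\hbar^{g+1}$ is determined by the genus $0$ part of the theory and by the integrals
$$
\int_{\oM_{h,n}}\lambda_h\,c_{h,n}(\mu_1,\ldots,\mu_n)\prod\psi_i^{d_i},\qquad 1\le h\le g,\quad\sum(d_i+|\mu_i|-1)\le B_h.
$$
\end{proposition}

\subsection{Examples}

\subsubsection{Rank one}

Here $b=D=0$ and $B_g=g-2$, so Theorem~\ref{theorem:correlators} reduces to the vanishing theorem quoted in Section~\ref{subsection:relations}. Consider the theory $1+\varepsilon\lambda_1+\cdots+\varepsilon^g\lambda_g$. An integral $\int\lambda_g\lambda_j\prod\psi_i^{d_i}$ has weight $2g-3-j$, and $\lambda_g^2=0$. So the initial data in Proposition~\ref{proposition:hierarchy} are the $\lambda_g\lambda_{g-1}$-integrals. Integrals of this type also appear in the computation of the hierarchy in~\cite{Bur15}.

\subsubsection{Projective spaces}

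For $\mbP^r$, part~(2) of Theorem~\ref{theorem:GW} reduces the invariants of genus $g$ and degree $d$ to lower order as soon as $(r+1)d>(r-1)g+1$. This covers all positive degrees for $\mbP^1$ in every genus and for every $\mbP^r$ in genus $1$.

\subsubsection{Sharpness}

\begin{proposition}\label{proposition:sharp}
Let $g\ge 2$, $b\ge 1$ and $V=\mbC[x_1,\ldots,x_b]/(x_1^6,\ldots,x_b^6)$. For every power series $f(s_1,\ldots,s_b)$ there is a CohFT with Frobenius algebra $V$ such that the classes of genus $h\ne g$ do not depend on $f$, the classes $c^s_{g,n}$ vanish for $n<bg$, and
$$
\int_{\oM_{g,bg}}c^s_{g,bg}(\underbrace{x_1^2,\ldots,x_1^2}_{g},\ldots,\underbrace{x_b^2,\ldots,x_b^2}_{g})=f(s_1,\ldots,s_b).
$$
\end{proposition}

The proof is in Appendix~\ref{appendix}. Thus $bg+1$ cannot be replaced by $bg-1$ in Theorem~\ref{theorem:classes}, and the initial data can contain an arbitrary function of $b$ variables.

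\section{Proofs of the reconstruction theorems}\label{section:proofs}

In Section~\ref{subsection:cocycles} we show that the leading term of the difference of two theories satisfies a simple system of linear conditions. In Section~\ref{subsection:basic} we use the DR relations to express any solution of this system through classes with few marked points. In Section~\ref{subsection:weight estimate} we estimate the weights, and in Section~\ref{subsection:end} we deduce the results of Section~\ref{section:main}. The genus $g\ge 1$ is fixed throughout.

\subsection{Cocycles}\label{subsection:cocycles}

Let $N$ be one of three graded subspaces of $H^{\ev}(\oM_{g,I})$: the zero subspace, the tautological ring $R$, or its orthogonal complement $R^\perp$ under the Poincar\'e pairing. We make the same choice for all $I$ and put $\cH_I:=H^{\ev}(\oM_{g,I})/N$. By Section~\ref{subsection:tautological} and the projection formula, the following operations descend to these quotients:
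\begin{itemize}
\item multiplication by tautological classes;
\item the maps $p_*$ and $p^*$;
\item the maps $\iota_S^*$ and $\iota_{S*}$ between $\cH_I$ and $\cH_{(I\setminus S)\sqcup\{\bullet\}}\otimes H^*(\oM_{0,S\sqcup\{\bullet\}})$.
\end{itemize}
The maps $p^*$ remain injective, because $p_{e*}(\delta_{\{i,e\}}\cdot p_e^*\gamma)=\gamma$.

\begin{definition}
A \emph{cocycle} on an algebra $A$ is a collection of linear maps $\alpha\colon A^{\otimes I}\to\cH_I$, defined for all nonempty finite sets $I$ and compatible with relabelling, such that
\begin{enumerate}
\item[(C1)] $\alpha\left((v_i)_{i\in I},\un\right)=p^*\alpha\left((v_i)_{i\in I}\right)$;
\item[(C2)] $\iota_S^*\alpha\left((v_i)_{i\in I}\right)=\alpha\left((v_i)_{i\notin S},\prod_{i\in S}v_i\right)\otimes 1$;
\item[(C3)] $\cB_I\cdot\alpha\left((v_i)_{i\in I}\right)=0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma:leading}
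Let $c$ and $c'$ be two CohFTs on $(V,\eta,\un)$. Suppose that either $N=0$ and their classes of genus less than $g$ agree, or $N=R^\perp$ and their correlators of genus less than $g$ agree. If the components of $c_{g,n}-c'_{g,n}$ of degree less than $k$ lie in $N$ for all $n\ge 1$, then the components of degree $k$ form a cocycle on $V$.
\end{lemma}
\begin{proof}
Property (C1) is the unit axiom. In both cases the genus $0$ classes of the two theories agree. Hence $\iota_S^*(c_{g,n}-c'_{g,n})$ is the contraction of a genus $g$ difference with $c_{0,|S|+1}$. In degree $k$ and modulo $N$, only the degree $0$ part of $c_{0,|S|+1}$ contributes, and this gives (C2).

On a boundary divisor that is not a tail divisor, $c_{g,n}$ and $c'_{g,n}$ are expressed through classes of lower genus. So their restrictions agree if $N=0$, and have the same integrals against tautological classes if $N=R^\perp$. The projection formula now gives (C3).
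\end{proof}

\begin{lemma}\label{lemma:merging}
Let $\alpha$ be a cocycle, and let $e\ne i$ be two marked points. Then
$$
p_{e*}\big(\Delta_{ei}\cdot\alpha(\ldots,v_i,\ldots,v_e)\big)=\alpha(\ldots,v_iv_e,\ldots).
$$
\end{lemma}
\begin{proof}
We have $\Delta_{ei}=\sum_{S\supset\{e,i\}}\delta_S$. By (C2), the product $\delta_S\cdot\alpha$ is the push-forward under $\iota_S$ of a class pulled back from the genus $g$ factor. If $|S|\ge 3$, then $p_e\circ\iota_S$ forgets a point of the genus $0$ factor, so this term is killed by $p_{e*}$. If $S=\{e,i\}$, then $p_e\circ\iota_S$ is an isomorphism, and we obtain the right-hand side.
\end{proof}

\subsection{Reduction to basic classes}\label{subsection:basic}

Let $\alpha$ be a cocycle on $A$. Fix $x_1,\ldots,x_b\in A$ and $m\ge 1$. A \emph{basic class} is a class of the form
\begin{gather}\label{eq:basic}
p_{F*}\,\alpha\big(u_1,\ldots,u_m,\nu_1,\ldots,\nu_r,(y_e)_{e\in F}\big)\in\cH_{\{1,\ldots,m+r\}}.
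\end{gather}
Here $u_i\in A$, the $\nu_i$ are monomials of positive length, and each $y_e$ is one of the monomials $x_j$ or $x_j^2$. The number $q$ of squares among the $y_e$ is required to satisfy
\begin{gather}\label{eq:bound}
|\nu_1|+\cdots+|\nu_r|+q\le bg.
\end{gather}
In particular, at most $m+bg$ of the points in~\eqref{eq:basic} are not forgotten points carrying one of the~$x_j$.

\begin{proposition}\label{proposition:key}
For any $u_1,\ldots,u_m\in A$ and any monomials $\mu_1,\ldots,\mu_n$, the class $\alpha(u_1,\ldots,u_m,\mu_1,\ldots,\mu_n)$ is a sum of pull-backs of basic classes multiplied by tautological classes.
\end{proposition}
\begin{proof}
\emph{Step 1: one point for each factor.} Let $I=\{1,\ldots,m+n\}$, and denote the first point by~$o$. Let $E$ be a set with one element for each factor of each of the monomials $\mu_1,\ldots,\mu_n$. If $e\in E$ corresponds to a factor $x_j$ of $\mu_i$, we call $j(e):=j$ the colour of $e$ and put $f(e):=m+i$. For a tautological class $P$ on $\oM_{g,I\sqcup E}$ define
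$$
[P]:=p_{E*}\Big(P\cdot\alpha\big(u_1,\ldots,u_m,\un,\ldots,\un,(x_{j(e)})_{e\in E}\big)\Big)\in\cH_I.
$$
By (C3), we have $[P]=0$ for $P\in\cB_{I\sqcup E}$. By equivariance, $[P]$ does not change if we apply to $P$ a permutation of $E$ that preserves the colours.

Call $P$ \emph{simple} if it is the product of a tautological class $\gamma$ pulled back from $\oM_{g,I}$ and of factors $\Delta_{ei}$ and $\Delta_{ee'}$, where $i\in I$, $e\ne e'\in E$, and each element of $E$ occurs at most once. For simple $P$ we can compute $[P]$ by the projection formula and Lemma~\ref{lemma:merging}:
\begin{itemize}
\item a factor $\Delta_{ei}$ removes the point $e$ and multiplies the insertion at $i$ by $x_{j(e)}$;
\item a factor $\Delta_{ee'}$ replaces the points $e$ and $e'$ by one point with the insertion $x_{j(e)}x_{j(e')}$;
\item the remaining points of $E$ are forgotten, and the result is multiplied by $\gamma$.
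\end{itemize}
In particular,
\begin{gather}\label{eq:start}
\alpha(u_1,\ldots,u_m,\mu_1,\ldots,\mu_n)=\Big[\prod_{e\in E}\Delta_{e,f(e)}\Big].
\end{gather}

\emph{Step 2: splitting the diagonals.} Let $\epsilon_i$ be the standard basis of $\mbZ^{I\sqcup E}$. For any two points $i$ and $i'$, possibly equal, put
$$
\pi_{ii'}:=Q(\epsilon_i-\epsilon_o,\epsilon_{i'}-\epsilon_o)=\Delta_{ii'}-\Delta_{io}-\Delta_{i'o}+\Delta_{oo}.
$$
Then $\Delta_{e,f(e)}=\pi_{e,f(e)}+\Delta_{eo}+(\Delta_{f(e),o}-\Delta_{oo})$, and the term in parentheses is pulled back from $\oM_{g,I}$. So the product in~\eqref{eq:start} is a sum of classes
\begin{gather}\label{eq:term}
\gamma\prod_{e\in E_1}\pi_{e,f(e)}\prod_{e\in E_2}\Delta_{eo},
\end{gather}
where $E_1,E_2\subset E$ are disjoint and $\gamma$ is pulled back from $\oM_{g,I}$.

\emph{Step 3: the DR relations.} Fix a colour. Let $G\subset E_1$ be the set of elements of this colour, and let $k=|G|$. Consider the vectors
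$$
a=\sum_{e\in G}a_e(\epsilon_e-\epsilon_o),\qquad a'=\sum_{e\in G}a'_e(\epsilon_{f(e)}-\epsilon_o),
$$
and the following polynomials in the variables $a_e$ and $a'_e$, where $e$ and $e'$ run over $G$:
\begin{gather*}
\theta:=Q(a,a)=\sum a_ea_{e'}\pi_{ee'},\qquad\ell:=Q(a,a')=\sum a_ea'_{e'}\pi_{e,f(e')},\\
\theta':=Q(a',a')=\sum a'_ea'_{e'}\pi_{f(e),f(e')}.
\end{gather*}
Apply Lemma~\ref{lemma:DR} to the vector $a+ta'$ for all integer values of $t$, $a_e$ and $a'_e$. It shows that every coefficient of the polynomial $(\theta+2t\ell+t^2\theta')^{g+1}$ lies in $\cB_{I\sqcup E}$. By Lemma~\ref{lemma:ideal}, modulo $\cB_{I\sqcup E}$ the polynomial $\ell^k$ is a linear combination of the products $(\theta\theta')^{q'}\ell^{r'}$ with $2q'+r'=k$ and $q'+r'\le g$.

Now take the coefficient of $\prod_{e\in G}a_ea'_e$. In $\ell^k$ it equals
$$
k!\sum_\sigma\prod_{e\in G}\pi_{\sigma(e),f(e)},
$$
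where $\sigma$ runs over the permutations of $G$. The other factors of~\eqref{eq:term} do not involve the points of~$G$. So inside the bracket $[\,\cdot\,]$ we may replace $\prod_{e\in G}\pi_{e,f(e)}$ by this coefficient divided by $(k!)^2$.

In $(\theta\theta')^{q'}\ell^{r'}$ the same coefficient is a sum of products, each consisting of a class pulled back from $\oM_{g,I}$, of $q'$ factors $\pi_{ee'}$ and of $r'$ factors $\pi_{ei}$ with $i\in I$. Each element of $G$ occurs exactly once in such a product. We have thus replaced the $k$ factors of the given colour by at most $g$ factors.

\emph{Step 4: counting.} We carry out Step~3 for each of the $b$ colours and then expand every $\pi$ in terms of the classes $\Delta$. All the resulting terms are simple. A factor $\pi_{ei}$ contributes at most one factor $\Delta_{ei}$ with $i\ne o$. A factor $\pi_{ee'}$ contributes at most one factor $\Delta_{ee'}$, and $e$ and $e'$ have the same colour. Hence each term contains at most $bg$ factors of these two kinds. All its other factors involving points of $E$ have the form $\Delta_{eo}$, and they only change the insertion $u_1$.

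We evaluate each term as in Step~1. Then we use (C1) to remove those of the points $m+1,\ldots,m+n$ that still carry the empty monomial. The result is a tautological class times the pull-back of a class~\eqref{eq:basic} satisfying~\eqref{eq:bound}.
\end{proof}

\subsection{The weight estimate}\label{subsection:weight estimate}

\begin{proposition}\label{proposition:weight}
Let $N=R^\perp$, and suppose that $A$ is spanned by the monomials of length at most $D$. Let $\alpha$ be a cocycle on $A$ such that $\int\prod\psi_i^{d_i}\cdot\alpha(\mu_1,\ldots,\mu_n)=0$ whenever $\sum(d_i+|\mu_i|-1)\le B_g$. Then $\alpha=0$.
\end{proposition}
\begin{proof}
For a homogeneous tautological class $\gamma$, define the weight of the integral $\int\gamma\cdot\alpha(\mu_1,\ldots,\mu_n)$ to be $\deg\gamma+\sum(|\mu_i|-1)$. We first show, by induction on $n$, that all such integrals of weight at most $B_g$ vanish. By (C3) there are two cases.

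Suppose that $\gamma$ is a monomial in $\psi$- and $\kappa$-classes. Then it is a combination of push-forwards of $\psi$-monomials, and forgetting a point lowers the degree by one. By (C1), the integral is a combination of $\psi$-integrals with additional insertions $\un$. These have the same weight, so they vanish by assumption.

Suppose that $\gamma=\iota_{S*}(\gamma_1\otimes\gamma_0)$. By (C2), the integral equals
$$
\int\gamma_0\cdot\int\gamma_1\,\alpha\Big((\mu_i)_{i\notin S},\prod_{i\in S}\mu_i\Big).
$$
The first factor vanishes unless $\deg\gamma_0=|S|-2$. In that case the second factor has the same weight as the original integral and has fewer points, so it vanishes by induction.

By Proposition~\ref{proposition:key} with $m=1$, it remains to show that a basic class~\eqref{eq:basic} pairs to zero with every homogeneous tautological class $\gamma$ on $\oM_{g,1+r}$. We may assume that $u_1$ is a monomial of length at most $D$. If $\deg\gamma>g-1+r$, then $p_F^*\gamma$ lies in the ideal $\cB$ by Lemma~\ref{lemma:vanishing}, and the pairing vanishes by (C3). Otherwise, by~\eqref{eq:bound}, the pairing is an integral of weight
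$$
\deg\gamma+(|u_1|-1)+\sum_{i=1}^r(|\nu_i|-1)+q\le(g-1+r)+(D-1)+(bg-r)=B_g,
$$
and so it vanishes as well.
\end{proof}

\subsection{End of the proofs}\label{subsection:end}

The classes with no marked points are recovered from $c_{g,1}(\un)=p^*c_{g,0}$, so we only consider $n\ge 1$.

\begin{proof}[Proof of Theorem~\ref{theorem:classes}]
Let $c$ and $c'$ have the same data, and suppose that their genus $g$ parts differ. Take $N=0$, and let $\alpha$ be the nonzero component of the difference of lowest degree. It is a cocycle by Lemma~\ref{lemma:leading}. Since $c^s_{g,n+1}(\ldots,\un)=p^*c^s_{g,n}(\ldots)$, the shifted classes of the two theories agree for all $n\le bg+1$.

Let $m=1$. Up to a scalar, a basic class is the push-forward of a homogeneous component of a coefficient of $c^s_{g,n}-c'^{\,s}_{g,n}$, where $n=1+r+q\le bg+1$. So all basic classes vanish. The monomials span $V$, and therefore Proposition~\ref{proposition:key} gives $\alpha=0$. This is a contradiction.
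\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:correlators}]
Take $N=R^\perp$. If the genus $g$ difference of two theories with the same data is nonzero modulo $N$, then its lowest nonzero component is a cocycle by Lemma~\ref{lemma:leading}. Its $\psi$-integrals of weight at most $B_g$ vanish by assumption. This contradicts Proposition~\ref{proposition:weight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:GW}]
Take $N=0$ for the statement about classes and $N=R^\perp$ for the statements about integrals. Let $c$ and $c'$ have the same data in lower order, and let $\alpha$ be the restriction of $c_{g,n,\beta}-c'_{g,n,\beta}$ to even insertions. In the splitting axiom for a tail divisor, the terms in which the tail has nonzero degree involve differences of lower order, so they vanish. The remaining term is given by the cup product. Hence $\alpha$ satisfies (C2) for the algebra $H^{\ev}(X)$. Properties (C1) and (C3) follow as in Lemma~\ref{lemma:leading}.

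For part~(1), we use~\eqref{eq:divisor} to remove from a basic class all the forgotten points carrying one of the $x_j$. What remains is a multiple of the push-forward of a value of $\alpha$ with at most $m+bg$ points. This value vanishes by the assumption and (C1). It remains to apply Proposition~\ref{proposition:key}.

For part~(2), we restrict $\alpha$ to $W$ and take $D=\dim X$. By~\eqref{eq:dimension}, a $\psi$-integral of $\alpha$ can be nonzero only if its weight equals $c_1(X)\cdot\beta+(\dim X-3)(1-g)$. The inequality in the theorem says exactly that this number is greater than $B_g$. So $\alpha$ vanishes on $W$ by Proposition~\ref{proposition:weight}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:homogeneous}]
We argue as for Theorem~\ref{theorem:classes}, with $b=1$ and $x_1=\xi$. Let $k$ be the degree of $\alpha$. By~\eqref{eq:homogeneity}, the class $p_*\alpha(\ldots,\xi)$ is expressed through the component of the difference of degree $k-1$, which is zero. So the basic classes with a forgotten point carrying $\xi$ vanish. The other basic classes involve at most $g+1$ points and vanish by assumption.
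\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:tautological}]
Take $N=R$. If the classes $c_{g,n}$ are not all zero modulo $N$, let $\alpha$ be their lowest nonzero component. Properties (C1) and (C2) follow as in Lemma~\ref{lemma:leading}. Property (C3) holds because the classes of lower genus are tautological. As in the proof of Theorem~\ref{theorem:classes}, the basic classes vanish, and so $\alpha=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:hierarchy}]
Let $c$ and $c'$ have the same data. We prove by induction on $h\le g$ that $\lambda_h(c_{h,n}-c'_{h,n})\in R^\perp$. The class $\lambda_h$ is compatible with the forgetful maps. It vanishes on the divisor of irreducible nodal curves, and it restricts to $\lambda_{h_1}\otimes\lambda_{h_2}$ on a separating divisor. So the proof of Lemma~\ref{lemma:leading} shows that the lowest component of $\lambda_h(c_{h,n}-c'_{h,n})$ that is nonzero modulo $R^\perp$, if there is one, is a cocycle in genus $h$. Proposition~\ref{proposition:weight} shows that there is no such component. Since the DR cycles are tautological~\cite{FP05}, the Hamiltonians of the two theories agree modulo $\hbar^{g+1}$.
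\end{proof}

\begin{remark}
The proofs are constructive. If we apply the same steps to a theory instead of a difference of two theories, we obtain identities whose additional terms have lower genus, lower cohomological degree or lower order. These terms can be written down using Pixton's formula and the algorithm of~\cite{CGJZ18}.
\end{remark}

\appendix

\section{Proof of Proposition~\ref{proposition:sharp}}\label{appendix}

We construct a cocycle from a single smooth curve and add it to a topological field theory.

\subsection{The cocycle}

Fix a smooth curve $C$ of genus $g\ge 2$ with Jacobian $J$. Let $o\in H^2(C)$ be the class of a point. Let $\gamma_j\in H^1(C)\otimes H^1(J^b)$ be the first Chern class of the normalized Poincar\'e bundle of the $j$-th factor. We have $\gamma_j^2=-2o\,\Theta_j$, where $\Theta_j$ is the theta class of this factor and $\int_J\Theta_j^g=g!$ \cite[Chapter~VIII]{ACGH85}.

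Introduce variables $d_1,\ldots,d_b$ and put $\xi_j:=d_jo+\gamma_j$. Each $\xi_j$ has positive degree along $C$, so the product of any three of them vanishes. Hence $x_j\mapsto\xi_j$ defines a ring homomorphism
$$
\phi\colon V\to H^{\ev}(C\times J^b)[d_1,\ldots,d_b]
$$
that kills all monomials of length at least $3$.

Let $C[n]$ be the fibre of $\oM_{g,n}\to\oM_g$ over $C$. It has natural maps $\kappa\colon C[n]\to\oM_{g,n}$ and $\rho\colon C[n]\to C^n$. Define
$$
\alpha^d(v_1,\ldots,v_n):=\kappa_*\rho^*\int_{J^b}\prod_{i=1}^n\mathrm{pr}_i^*\phi(v_i),
$$
where $\mathrm{pr}_i\colon C^n\times J^b\to C\times J^b$ are the projections. Property (C1) follows by base change. Property (C2) holds because $\kappa$ is transverse to the tail divisors, $\rho$ maps them to diagonals and $\phi$ is multiplicative. The image of $\kappa$ is disjoint from all the other boundary divisors, so $\alpha^d$ restricts to zero on them.

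Forgetting a point that carries $x_j$ multiplies $\alpha^d$ by $\int_C\xi_j=d_j$. So the shift multiplies $\alpha^d$ by $e^{\sum s_jd_j}$. Each class $\phi(v_i)$ has real degree at most $2$ along $J^b$, and $J^b$ has real dimension $2bg$. Therefore $\alpha^d=0$ for $n<bg$. For $n=bg$ and the insertions of Proposition~\ref{proposition:sharp}, the identity $\xi_j^2=-2o\,\Theta_j$ gives $\int\alpha^d=(-2)^{bg}(g!)^b$.

Choose a linear functional $L\colon\mbC[d_1,\ldots,d_b]\to\mbC$ such that $(-2)^{bg}(g!)^b\,L\big(e^{\sum s_jd_j}\big)=f(s)$, and put $\alpha:=L(\alpha^d)$.

\subsection{The theory}

Let $\eta(u,v)$ be the coefficient of $\prod x_j^5$ in $uv$. Let $e_i$ be the monomial basis of $V$, and let $e^i$ be the dual basis. The element $H:=\sum e_ie^i=6^b\prod x_j^5$ satisfies $H^2=0$. The classes
$$
\omega_{h,n}(v_1,\ldots,v_n):=\eta(H^h,v_1\cdots v_n)\in H^0(\oM_{h,n})
$$
form a CohFT, and they vanish for $h\ge 2$. Define $c_{h,n}:=\omega_{h,n}$ for $h\ne g$ and $c_{g,n}:=\alpha$.

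The unit axiom is clear. The gluing axioms in genus at most $g$ follow from those for $\omega$ and from the properties of $\alpha$ established above. In genus greater than $g$ we must check that the contractions involving $\alpha$ vanish. Since $|e_i|+|e^i|=5b\ge 5$, one of the monomials $e_i$ and $e^i$ has length at least $3$. Hence the contraction of $\alpha$ with itself vanishes, both at a separating and at a non-separating node. The contraction of $\alpha$ with $\omega_{h,n}$ for $h\ge 1$ inserts into $\alpha$ an element divisible by $H$, so it vanishes too. Thus $c$ is a CohFT with the required properties. \qed

\end{document}
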